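\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm}

\def\RR{{\mathbb R}} \def\TT{{\mathbb T}} \def\ZZ{{\mathbb Z}} \def\QQ{{\mathbb Q}}
\def\cA{\mathcal{A}} \def\cR{\mathcal{R}} \def\cC{\mathcal{C}}
\def\cK{\mathcal{K}} \def\cH{\mathcal{H}} \def\cF{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\mathrm{Per}}

\newtheorem*{mainteo}{Main Theorem}
\newtheorem*{adendum}{Addendum}
\newtheorem*{cor*}{Corollary}
\newtheorem*{quest}{Question}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}
\numberwithin{equation}{section}

\title[Attractors in the isotopy class of Anosov]{Partially hyperbolic diffeomorphisms of $\TT^3$ isotopic to Anosov need not be chain-recurrent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every linear Anosov automorphism of $\TT^3$ whose eigenvalues have distinct moduli is isotopic to a strong partially hyperbolic diffeomorphism which is not chain-recurrent. This diffeomorphism can be taken real-analytic and structurally stable, with chain-recurrent set made of one hyperbolic attractor and one hyperbolic repeller.
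\end{abstract}
\maketitle

\section{Introduction}

\subsection{Isotopy classes vs. recurrence}

Anosov diffeomorphisms of $\TT^3$ are transitive, and Ma\~n\'e \cite{Man} found non-hyperbolic deformations of them which are still robustly transitive. It is tempting to think that the isotopy class and partial hyperbolicity are enough to explain this.

\begin{quest}
Is every partially hyperbolic diffeomorphism of $\TT^3$ isotopic to Anosov transitive, or at least chain-recurrent?
\end{quest}

For chain-recurrence the question is raised in \cite{Pot}, and for transitivity it is \cite[Question 1.1]{HS}. The main theorem of \cite{Pot} says that such a diffeomorphism has a unique quasi-attractor and a unique quasi-repeller, so the problem is whether these two sets coincide. Transitivity holds for conservative $C^2$ diffeomorphisms \cite{HU} and under a condition on the expansion of volume \cite{HUY}. Outside this setting, Bonatti and Guelman \cite{BG} constructed partially hyperbolic attractor-repeller pairs derived from Anosov flows, and Shi \cite{Shi} did so on nilmanifolds. A footnote in \cite{Pot} suggests that such pairs should exist in the class of Anosov, and locates the difficulty in keeping partial hyperbolicity on the wandering set.

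We show that the answer is negative in every isotopy class where the question makes sense. Thus the theorem of \cite{Pot} cannot be strengthened to chain-recurrence in any of them.

This contradicts two statements in the literature. The preprint \cite{Gan} claims a positive answer for chain-recurrence; see Remark \ref{R.Gan}. The same assertion is quoted in \cite{CP}, from a further work which we have not seen, and is used there to deduce Corollary D (open and dense minimality of the strong foliations in the class of Anosov). Our examples contradict that corollary as well. They are compatible with Theorems A--C of \cite{CP}, which allow trapping regions. In view of this conflict the construction is given in full, and it uses no result on the structure of these diffeomorphisms.

\subsection{Precise statement of the results}

A diffeomorphism $f$ of $\TT^3$ is \emph{partially hyperbolic} if it preserves a continuous splitting $E^s\oplus E^c\oplus E^u$ into line bundles such that, for some $k\geq1$ and at every point,
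$$\|Df^k|_{E^s}\|<\min\{1,\|Df^k|_{E^c}\|\},\qquad \max\{1,\|Df^k|_{E^c}\|\}<\|Df^k|_{E^u}\|.$$
A \emph{trapping region} is an open set $\emptyset\neq V\neq\TT^3$ with $f(\overline V)\subset V$. A map with a trapping region is neither chain-recurrent nor transitive, and the region persists under $C^0$-small perturbations. An invariant compact set is \emph{transitive} if it contains a dense forward orbit.

If a hyperbolic matrix $A\in GL(3,\ZZ)$ is isotopic to a partially hyperbolic diffeomorphism, its eigenvalues have distinct moduli \cite{PotFol}, and so they are real. After replacing $A$ by $A^{-1}$ if needed, they satisfy
\begin{equation}\label{E.eig}
|\lambda_1|<|\lambda_2|<1<|\lambda_3|.
\end{equation}

\begin{mainteo}
Let $A\in GL(3,\ZZ)$ satisfy \eqref{E.eig}. There is a real-analytic partially hyperbolic diffeomorphism $f:\TT^3\to\TT^3$, isotopic to $A$, whose chain-recurrent set is the disjoint union of a transitive hyperbolic attractor $\cA$ and a transitive hyperbolic repeller $\cR$. Moreover, $f$ is structurally stable.
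\end{mainteo}

The examples are as close to the linear model as one could ask. Let $e$ be an eigenvector for $\lambda_2$.

\begin{adendum}
Given $\eps>0$, one can take $f^{-1}(p)=A^{-1}p+\omega(p)e$, where $\omega$ is a trigonometric polynomial with $|\omega|<\eps$, in such a way that $E^c=\RR e$ and
$$|\lambda_2|-\eps\leq\|Df|_{E^c}\|\leq 1+\eps \quad\text{everywhere}.$$
\end{adendum}

The upper bound cannot be lowered below $1$, since $f$ would then be Anosov. The Main Theorem also shows that the situation studied in the Addendum of \cite{Pot} does occur; by that result, $f|_\cR$ has entropy $-\log|\lambda_1|$. Finally, it settles \cite[Question 2]{Pot} for the torus.

\begin{cor*}
Every isotopy class of $\TT^3$ which contains a partially hyperbolic diffeomorphism contains a non-empty $C^1$-open set of partially hyperbolic diffeomorphisms with a trapping region. None of these is transitive or has a minimal strong foliation.
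\end{cor*}

\subsection{Organization of the paper}

Section \ref{S.Prop} fixes the notation and builds a tower for $A$. Section \ref{S.Attr} reduces the problem to a topological one: it is enough to find a \emph{homeomorphism} with a trapping region which differs from $A^{-1}$ by a displacement along the lines parallel to $e$. In section \ref{S.Curves} we iterate curves by $A^{-1}$ and round them to a grid each time they cross the tower. The resulting curves have finitely many local shapes and do not cross locally. Section \ref{S.Proof} thickens them into a trapping region and completes the proofs.

Several ingredients are adapted from elsewhere. The tower is a version of Krieger's markers \cite{Kr} and of the topological towers of \cite{BC}. The series in section \ref{S.Attr} imitates the usual construction of adapted metrics. Modifying a curve at each iterate so that it avoids an open set goes back to Hancock \cite{Han}, and our picture of the repeller comes from the fractal boundaries of Markov partitions \cite{Bed}.

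\section{Some properties}\label{S.Prop}

\subsection{Standing notation}

Put $B=A^{-1}$ and choose linear coordinates $(x,y,z)$ in which
$$B(x,y,z)=(ax,by,cz),\qquad |a|>|b|>1>|c|,\qquad e=(0,1,0).$$
Then $\TT^3=\RR^3/\Gamma$ for a $B$-invariant lattice $\Gamma$. We use the sup norm, identify subsets of $\TT^3$ with $\Gamma$-invariant subsets of $\RR^3$, and write $s$ for the sign of $b$. The coordinate $z$ is the \emph{height}. Lines parallel to $e$ are \emph{center lines}, and their compact intervals are \emph{center segments}.

The characteristic polynomial of $A$ has no root $\pm1$, so it is irreducible over $\QQ$. Hence every center line is dense in $\TT^3$, and $z(\Gamma)$ is dense in $\RR$. By compactness, a non-empty open subset of $\TT^3$ meets all sufficiently long center segments.

Let $\cH$ be the set of maps
$$G(x,y,z)=(ax,\ by+\omega(x,y,z),\ cz)$$
with $\omega$ continuous and $\Gamma$-periodic, and with $s(by+\omega)$ strictly increasing in $y$. They induce homeomorphisms of $\TT^3$, isotopic to $B$ by scaling $\omega$. We write $\|G\|=\sup|\omega|$. Summing a geometric series gives
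\begin{equation}\label{E.iter}
|y(G^kp)-b^ky(p)|\leq \max\{1,|b|^k\}\,\frac{\|G\|}{|b|-1}\qquad(k\in\ZZ).
\end{equation}

Throughout, $\theta$ and $\kappa$ are fixed numbers with $|c|<\theta<1$ and $|b|<\kappa<|a|$.

\subsection{Hyperbolicity}

\begin{lema}\label{L.PH}
If $G\in\cH$ is $C^1$ and $\theta\leq|b+\partial_y\omega|\leq\kappa$, then $G^{-1}$ is a partially hyperbolic diffeomorphism with $E^c=\RR e$.
\end{lema}

\begin{proof}
The Jacobian of $G$ does not vanish, and $DG$ preserves $\RR e$. It sends the direction $(1,v,0)$ to $(1,v',0)$, where $v'=(\partial_x\omega+(b+\partial_y\omega)v)/a$. This is a contraction in $v$ of ratio at most $\kappa/|a|$. So there is a continuous invariant line field $E^s$ of this form, and on it $DG$ multiplies the $x$-component by $a$. In the same way $DG^{-1}$ contracts the slopes of the directions $(0,v,1)$, with ratio at most $|c|/\theta$. This gives $E^u$, on which $DG$ multiplies the $z$-component by $c$. The required inequalities follow from $|c|<\theta<1<\kappa<|a|$.
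\end{proof}

For a trapping region $V$ of a homeomorphism $G$, set
$$\Lambda^+=\bigcap_{k\geq0}G^k(V),\qquad \Lambda^-=\bigcap_{k\geq0}G^{-k}(\TT^3\setminus V).$$
These are disjoint, non-empty, compact invariant sets, and their union contains the chain-recurrent set. A point lies outside $\Lambda^+$ exactly when its backward orbit tends to $\Lambda^-$, and symmetrically.

We use two classical facts. If the chain-recurrent set of a diffeomorphism is hyperbolic, then the diffeomorphism satisfies Axiom A and this set is a finite union of transitive basic sets, among which there are an attractor and a repeller \cite{Shub}. If moreover the diffeomorphism is $C^2$ and all its stable and unstable manifolds meet transversely, it is structurally stable \cite{Rob}.

\subsection{A tower}\label{SS.Tower}

Fix $n\geq1$. Let $\Per\subset\RR^3$ be the lift of the finite set of points of period at most $n$ for $A$. A height is \emph{special} if it belongs to $z(\Per)$. Special heights are dense, as $\Gamma\subset\Per$.

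Choose $r,h>0$ with $h\in z(\Gamma)$ and $r\notin x(\QQ\Gamma)\cup y(\QQ\Gamma)$. Take them so small that the box $\Delta=[-r,r]^2\times[-h,h]$ has the following property: if $o,o'\in\Per$, $|j|\leq n$ and $A^j(o+\Delta)$ meets $o'+\Delta$, then $o'=A^jo$. Define
\begin{gather*}
N=\Per+(-r,r)^2\times(-h,h),\qquad N'=\Per+(-r,r)^2\times(-|c|h,|c|h),\\
N_0=\Per+(-r/2,r/2)^2\times(-h,h).
\end{gather*}

\begin{lema}\label{L.Tower}
There are an integer $T_0$ and a family of pairwise disjoint boxes $Z_i=E_i\times J_i$, where $E_i$ is an open rectangle containing a compact rectangle $E_i'$ and $J_i$ is a bounded interval, with the following properties. The family is $\Gamma$-invariant with finitely many orbits, and, writing $Z=\bigcup Z_i$ and $Z'=\bigcup E_i'\times J_i$:
\begin{enumerate}
\item[(a)] $Z\cap A^jZ=\emptyset$ for $1\leq j\leq n$, and $Z\cap N'=\emptyset$;
\item[(b)] the endpoints of each $J_i$ are special heights;
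\item[(c)] the two components of $N\setminus N'$ next to each $o\in\Per$ belong to the family, and for them $E_i'\supset(x(o),y(o))+[-r/2,r/2]^2$;
\item[(d)] for every $p$, one of the points $p,Ap,\dots,A^{T_0}p$ lies in $Z'\cup N_0$.
\end{enumerate}
\end{lema}

\begin{proof}
Call a plane \emph{transient} if it is $\{x=t\}$ with $t\notin x(\QQ\Gamma)$, or $\{y=t\}$ with $t\notin y(\QQ\Gamma)$, or $\{z=t\}$ with $t\notin z(\QQ\Gamma)$ or $t$ special. This class is invariant under $A$ and $\Gamma$, and it contains the planes of the faces of $N$ and $N'$.

The orbit of a point of non-special height meets the $\Gamma$-translates of a given transient plane at most once. Indeed, it never has special height. Two visits to $\{x=t\}+\Gamma$ would give $(a^k-1)t\in x(\Gamma)$ for some $k\geq1$, so that $t\in x((B^k-I)^{-1}\Gamma)\subset x(\QQ\Gamma)$. The other two coordinates are treated alike.

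By the choice of $\Delta$, the set $N\setminus N'$ is disjoint from its first $n$ iterates. Let $Y_0$ be its interior. Cover $\RR^3\setminus N$ by the $\Gamma$-translates of open boxes $U_1,\dots,U_m$ with transient faces. We take each $U_k$ so small that it embeds in $\TT^3$ and is disjoint there from its first $n$ iterates. Define
$$Y_k=Y_{k-1}\cup\Big((U_k+\Gamma)\setminus\Big(\overline N\cup\bigcup_{|j|\leq n}A^j\,\overline{Y_{k-1}}\Big)\Big),\qquad Y=Y_m.$$
Then $Y\cup(N\setminus N')$ is disjoint from $N'$ and from its own first $n$ iterates. Every point outside $\overline N$ lies in $A^j\overline Y$ for some $|j|\leq n$.

Only finitely many boxes, all with transient faces, are involved inside each $U_k$. Cut $U_k$ along their faces. We obtain a $\Gamma$-invariant family of disjoint open boxes in $Y$, with finitely many orbits and including the components of $Y_0$, which covers $\overline Y\setminus\Pi$. Here $\Pi$ is the union of the $\Gamma$-translates of finitely many transient planes.

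Let $\Sigma\subset\TT^3$ be the compact set of points whose forward $A$-orbit misses $N_0$, and let $p\in\Sigma$. The height of $p$ is not special, since otherwise its orbit would converge to $\Per$. Hence the orbit is outside $\overline N$ infinitely often, because $A$ expands heights, and it meets $\Pi$ only finitely often. So it enters one of our open boxes.

By compactness, all points near $\Sigma$ enter fixed compact sub-boxes within a bounded time. All the remaining points enter the open set $N_0$ within a bounded time. These sub-boxes, enlarged if necessary for (c), give the $E_i'$ and $T_0$. Finally, replace $Y_0$ by $N\setminus N'$, and shrink slightly the vertical intervals of the other boxes to obtain (b).
\end{proof}

\section{Attracting regions}\label{S.Attr}

Here we show that, within $\cH$, partial hyperbolicity can always be recovered. The idea is to measure center segments by a weighted sum of the sizes of all their iterates.

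\begin{prop}\label{P.Smooth}
Let $G\in\cH$ have a trapping region $V$, with associated sets $\Lambda^\pm$, and let $\xi>0$. There is $F\in\cH$, given by a trigonometric polynomial $\omega$, having a trapping region with associated sets $\Lambda_F^\pm$, such that:
\begin{enumerate}
\item $\theta\leq|b+\partial_y\omega|\leq\kappa$, and $\|F\|\leq C_*(\|G\|+\xi)$, where $C_*$ depends only on $b,\theta,\kappa$;
\item $|b+\partial_y\omega|<1$ on $\Lambda_F^+$ and $|b+\partial_y\omega|>1$ on $\Lambda_F^-$;
\item there are continuous surjections $\pi^\pm:\Lambda^\pm\to\Lambda_F^\pm$ with $\pi^\pm G=F\pi^\pm$, which are constant on each center segment contained in $\Lambda^\pm$.
\end{enumerate}
In particular, $F^{-1}$ is partially hyperbolic and its chain-recurrent set is hyperbolic.
\end{prop}

\begin{proof}
\emph{Step 1: a gauge on center segments.}
The open set $W=V\setminus G(\overline V)$ is non-empty because $\TT^3$ is connected. Put $\ell=\xi+2\|G\|/(|b|-1)$. By \eqref{E.iter}, for $k\geq 0$ the map $G^k$ stretches a center segment of length $\ell$ to length at least $|b|^k\xi$. Replacing $V$ by $G^{-k}(V)$ does not change $\Lambda^\pm$, so we may assume that every center segment of length $\ell$ meets $W$.

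Let $u$ be the distance to the complement of $W$, and let $\Psi_p(t)=\int_0^tu(p+t'e)\,dt'$. Choose $\tau>0$ with $|\Psi_p(\pm\ell)|\geq\tau$ for all $p$. Let $\Theta$ be the continuous function which equals $1$ on $(-\infty,-\tau]$, equals $0$ on $[\tau,\infty)$, and is affine in between. Define
$$P(p)=y(p)+\int_\RR\big(\Theta(\Psi_p(t))-\mathbf 1_{\{t<0\}}\big)\,dt.$$
The integrand vanishes for $|t|\geq\ell$. So $P-y$ is continuous, periodic and bounded by $\ell$. For $v>0$,
$$P(p+ve)-P(p)=\int_\RR\big(\Theta(\Psi_p(t)-\Psi_p(v))-\Theta(\Psi_p(t))\big)\,dt.$$
Thus the increment $[I]$ of $P$ along a non-degenerate center segment $I$ is non-negative, and it is positive exactly when $I$ meets $W$.

\smallskip
\emph{Step 2: a model with controlled slopes.}
Put $w_k=\kappa^{-k}$ for $k\geq0$ and $w_k=\theta^{|k|}$ for $k\leq0$, and define
$$S=\sum_{k\in\ZZ}w_k|b|^k,\qquad Y=\frac1S\sum_{k\in\ZZ}w_k\,s^k\,P\circ G^k.$$
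Since $\kappa>|b|$ and $\theta<1$, estimate \eqref{E.iter} shows that $Y-y$ is a uniformly convergent series of continuous periodic functions. It is bounded by a constant times $\|G\|+\xi$. The function $Y$ is non-decreasing on center lines. Writing $|I|_Y$ for its increment along $I$, and
$$\alpha=\sum_{k\leq0}w_k[G^kI],\qquad\beta=\sum_{k\geq1}w_k[G^kI],$$
we have
\begin{equation}\label{E.slopes}
S\,|I|_Y=\alpha+\beta,\qquad S\,|GI|_Y=\theta\alpha+\kappa\beta .
\end{equation}
If $I\subset V$ then $\beta=0$. If $I\cap V=\emptyset$ then $\alpha=0$.

The map $\Phi=(x,Y,z)$ induces a continuous surjection of $\TT^3$. Its fibers are center segments, possibly reduced to points, and by \eqref{E.slopes} they are permuted by $G$. So there is $\hat G\in\cH$ with $\hat G\Phi=\Phi G$. It multiplies the lengths of center segments by factors in $[\theta,\kappa]$, and $\|\hat G\|\leq\|G\|+(1+|b|)\sup|Y-y|$.

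A non-degenerate fiber misses $W$. Being connected, it lies either in $G(\overline V)$ or in the complement of $V$. Hence $V$ is a union of fibers. It follows that $\hat V=\Phi(V)$ is a trapping region for $\hat G$, with associated sets $\hat\Lambda^\pm=\Phi(\Lambda^\pm)$. The factor in \eqref{E.slopes} is exactly $\theta$ for segments in $\hat V$, and exactly $\kappa$ for segments in its complement. Also, $\Phi$ collapses each center segment in $\Lambda^\pm$, because all the iterates of such a segment miss $W$.

\smallskip
\emph{Step 3: smoothing.}
Let $\hat\omega$ be the periodic function defining $\hat G$. Let $\omega$ be its Fej\'er mean of large order, and $F$ the corresponding map. The Fej\'er kernel is a positive approximate identity, so $s(b+\partial_y\omega)\in[\theta,\kappa]$. As the order grows, this function tends to $\theta$ locally uniformly on $\hat V$, and to $\kappa$ locally uniformly outside the closure of $\hat V$. Also $F^{\pm1}\to\hat G^{\pm1}$ uniformly.

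So for large order $\hat V$ is a trapping region for $F$. The set $\Lambda_F^+$ lies in a fixed compact subset of $\hat V$, and $\Lambda_F^-$ lies in a fixed compact set disjoint from the closure of $\hat V$. This gives (1) and (2).

For (3), fix $\theta'\in(\theta,1)$ and a small $t>0$. For large order, $F$ and $\hat G$ are $(1-\theta')t$-close. Both contract center segments by a factor at most $\theta'$ in the $t$-neighborhood of $\hat\Lambda^+\cup\Lambda_F^+$, which lies in $\hat V$. Given $p\in\hat\Lambda^+$, let $S_k$ be the center segment of radius $t$ around $\hat G^kp$. Since $F$ and $\hat G$ act in the same way on $x$ and $z$, we have $F(S_k)\subset S_{k+1}$. Therefore $\bigcap_{k\geq0}F^k(S_{-k})$ is a single point $H(p)$, and it lies in $\Lambda_F^+$.

The map $H$ is the uniform limit of $F^k\hat G^{-k}$ on $\hat\Lambda^+$, so it is continuous and $H\hat G=FH$. Exchanging the roles of $F$ and $\hat G$ produces its inverse. Take $\pi^+=H\Phi$. The same argument for the inverse maps gives $\pi^-$.

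The last assertion follows from Lemma \ref{L.PH} and (2).
\end{proof}

\section{Rounding curves}\label{S.Curves}

\subsection{The rounding rule}

We first fix constants which depend only on $A$. Let
$$\lambda=|b/a|,\qquad L=\frac1{1-\lambda},\qquad D=1+L,\qquad C_0=\frac D{|b|-1}.$$
Take an integer $M$ with $|a|(M-1)\geq M+1$. Put $K=2M+3$ and $C=C_0+D+3(M+1)L$, and choose $n$ with
\begin{equation}\label{E.n}
4(M+1)L\lambda^n<1/K.
\end{equation}

Apply Lemma \ref{L.Tower} with this $n$. Choose, $\Gamma$-equivariantly, points $(x_i,y_i)\in E_i$ and Lipschitz functions $\chi_i:\RR^2\to[0,1]$, with compact support in $E_i$ and equal to $1$ near $E_i'$. For the boxes in (c) we take $(x_i,y_i)=(x(o),y(o))$. Let $\chi$ be equal to $\chi_i$ on $Z_i$ and to $0$ outside $Z$. On each plane of constant height, $\chi$ is Lipschitz with a uniform constant $L_\chi$. There is $\mu\in(0,r/2]$ such that, if $p$ and $p'$ have the same height and $|p-p'|\leq\mu$, then
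\begin{equation}\label{E.mu}
p\in Z'\cap Z_i\ \Rightarrow\ p'\in Z_i\text{ and }\chi(p')=1,\qquad p\notin Z\ \Rightarrow\ \chi(p')=0.
\end{equation}
Finally, let $\eta>0$ be any number with $C\eta\leq\mu$ and $DLL_\chi\eta\leq1$. We write $I_m(x)=[x-m\eta,x+m\eta]$.

A \emph{curve} is a pair $(\varphi,z)$, where $\varphi:\RR\to\RR$ is $L$-Lipschitz and $z\in\RR$. We think of it as the graph $\{(x,\varphi(x),z):x\in\RR\}$. The group $\Gamma$ acts on curves by translation. The image of $(\varphi,z)$ under $B$ is $(B\varphi,cz)$, where $B\varphi(x)=b\varphi(x/a)$.

The \emph{nodes} of the box $Z_i$ are the numbers $x_i+j\eta$, $j\in\ZZ$. Let $q_i\varphi$ be the function which is affine between consecutive nodes, and whose value at the $j$-th node is the least element of
\begin{equation}\label{E.grid}
y_i+\eta\big(\ZZ+\tfrac12+\tfrac jK\big)
\end{equation}
that is at least $\varphi(x_i+j\eta)$. Then $|q_i\varphi-\varphi|\leq D\eta$, and $\mathrm{Lip}(q_i\varphi)\leq\mathrm{Lip}(\varphi)+1$. With $p=(x,\varphi(x),z)$, define
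$$\rho_z\varphi(x)=\operatorname{median}\big\{\varphi(x)-D\eta\chi(p),\ q_i\varphi(x),\ \varphi(x)+D\eta\chi(p)\big\}\quad\text{if }p\in Z_i,$$
and $\rho_z\varphi(x)=\varphi(x)$ if $p\notin Z$. Thus $|\rho_z\varphi-\varphi|\leq D\eta$. The value $\rho_z\varphi(x)$ is $\varphi(x)$ when $\chi(p)=0$, and it is $q_i\varphi(x)$ when $p\in Z_i$ and $\chi(p)=1$.

\begin{lema}\label{L.Rho}
Let $\varphi$ and $\psi$ be $L$-Lipschitz. Then $\mathrm{Lip}(\rho_z\varphi)\leq\mathrm{Lip}(\varphi)+1$. If $\varphi\leq\psi$ on $I_1(x)$, then $\rho_z\varphi(x)\leq\rho_z\psi(x)$.
\end{lema}

\begin{proof}
The function $x\mapsto D\eta\chi(x,\varphi(x),z)$ is $1$-Lipschitz. So $\rho_z\varphi$ is locally either $\varphi$ or the median of three functions satisfying the stated bound.

For the second claim, note that the functions $y\mapsto y\pm D\eta\chi(x,y,z)$ are non-decreasing. If $(x,\varphi(x),z)$ and $(x,\psi(x),z)$ lie in the same box, the three entries of the median are therefore ordered. Otherwise the segment joining these points contains a point $(x,y_*,z)\notin Z$, and then $\rho_z\varphi(x)\leq y_*\leq\rho_z\psi(x)$.
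\end{proof}

Now define
$$\sigma_z\varphi=\rho_{cz}(B\varphi),\qquad\sigma(\varphi,z)=(\sigma_z\varphi,cz).$$
Since $\lambda L+1=L$, the map $\sigma$ sends curves to curves. It carries the translation by $\gamma\in\Gamma$ to the translation by $B\gamma$. By Lemma \ref{L.Rho} and the choice of $M$,
\begin{equation}\label{E.mono}
\varphi\leq\psi\text{ on }I_{M-1}(x)\quad\Longrightarrow\quad s(\sigma_z\psi-\sigma_z\varphi)\geq0\text{ on }I_M(ax).
\end{equation}

\subsection{Avoiding the special heights}

The rule $\rho_z$ is discontinuous in $z$ at the top and bottom faces of the boxes. We now find curves which stay away from these faces. Let $\cC$ be the $\Gamma$-invariant set of curves $(\varphi,z)$ such that
$$|\varphi(x(o))-y(o)|\geq\eta/2\quad\text{for every }o\in\Per\text{ with }|z-z(o)|<h.$$

\begin{lema}\label{L.C}
The set $\cC$ is non-empty, and $\sigma(\cC)\subset\cC$.
\end{lema}

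\begin{proof}
The points $o\in\Per$ with $|z(o)|<h$ have $2r$-separated projections to the $(x,y)$-plane. Let $\varphi$ be the maximum of $0$ and of the functions $\eta-|x-x(o)|$, taken over those of these points with $|y(o)|<\eta/2$. Then $(\varphi,0)\in\cC$.

Let now $(\varphi,z)\in\cC$, and let $o\in\Per$ satisfy $|cz-z(o)|<h$. Put $v=B\varphi(x(o))-y(o)$ and $p=(x(o),B\varphi(x(o)),cz)$. There are three cases.

If $|v|>r/2$, then $|\sigma_z\varphi(x(o))-y(o)|\geq r/2-D\eta\geq\eta/2$.

If $|v|\leq r/2$ and $|cz-z(o)|\geq|c|h$, then $p\in Z'$ by Lemma \ref{L.Tower}(c), and $x(o)$ is the node of index $0$. So $\sigma_z\varphi(x(o))\in y(o)+\eta(\ZZ+\frac12)$.

If $|v|\leq r/2$ and $|cz-z(o)|<|c|h$, then $p\in N'$, so the rounding does not move $p$. Moreover $|z-z(Ao)|<h$, and hence $|v|=|b|\,|\varphi(x(Ao))-y(Ao)|\geq\eta/2$.
\end{proof}

A curve $(\varphi,z)\in\sigma^T(\cC)$ has a \emph{history}, that is, curves $(\varphi_j,z_j)\in\sigma^{T-j}(\cC)$ for $0\leq j\leq T$, with $\varphi_0=\varphi$, $z_j=z/c^j$ and $\varphi_j=\rho_{z_j}B\varphi_{j+1}$. Given a point $p=(x,\varphi(x),z)$, we write $x^j=x/a^j$. The point $A^jp$ has first coordinate $x^j$ and height $z_j$. Each rounding moves points by at most $D\eta$, and $A$ divides $y$ by $b$. Therefore
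\begin{equation}\label{E.shadow}
|\varphi_j(x^j)-y(A^jp)|\leq C_0\eta\qquad(0\leq j\leq T).
\end{equation}

\begin{lema}\label{L.Slab}
For every $R>0$ there are $T_1\geq1$ and $\delta_1>0$ such that no curve in $\sigma^{T_1}(\cC)$ meets $\Per+[-R,R]^2\times[-\delta_1,\delta_1]$.
\end{lema}

\begin{proof}
Put $C_1=L+C_0+1$. Choose $j_0,j_1\geq1$ with $R|b|^{-j_0}\leq\eta$ and $|b|^{j_1}>2C_1$. Let $T_1=j_0+j_1$, and choose $\delta_1$ with $\delta_1|c|^{-T_1}<|c|h$.

Suppose that a point $p$ of such a curve lies in the slab around $o\in\Per$. Put $o_j=A^jo$ and $d_j=|\varphi_j(x(o_j))-y(o_j)|$. For $j_0\leq j\leq T_1$, the $x$- and $y$-coordinates of $A^jp$ are within $\eta$ of those of $o_j$, and $|z_j-z(o_j)|<|c|h$. By \eqref{E.shadow}, $d_j\leq C_1\eta$ for these $j$.

Since $(C_1+D)\eta<r$, for $j_0\leq j<T_1$ the point of $(B\varphi_{j+1},z_j)$ over $x(o_j)$ lies in $N'$. The rounding does not move it, so $d_j=|b|d_{j+1}$. But $d_{T_1}\geq\eta/2$ by the definition of $\cC$. Hence $d_{j_0}\geq|b|^{j_1}\eta/2>C_1\eta$, a contradiction.
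\end{proof}

By Lemma \ref{L.Tower}(b), there is $R\geq r$ such that the image under $A$ of each top or bottom face of a box $Z_i$ is contained in $\Per+[-R,R]^2\times\{0\}$. Fix the corresponding $T_1$ and $\delta_1$.

\begin{lema}\label{L.Visit}
There is an integer $T_2$ such that the following holds.
\begin{enumerate}
\item If $(\varphi,z)\in\sigma^{T_1}(\cC)$ and $|z'-z|\leq\delta_1$, then $\sigma_{z'}\varphi=\sigma_z\varphi$.
\item If $p$ lies on a curve in $\sigma^{T_1+T_2}(\cC)$, then $A^kp\in Z'$ for some $0\leq k\leq T_2$.
\end{enumerate}
\end{lema}

\begin{proof}
If (1) fails, there are $x$ and $i$ such that $(x,B\varphi(x))\in E_i$ and an endpoint of $J_i$ lies between $cz$ and $cz'$. Applying $A$, we find a point of $(\varphi,z)$ in one of the slabs excluded by Lemma \ref{L.Slab}.

For (2), let $T_2=T_0+m$, where $m$ satisfies $\delta_1|c|^{-m}\geq h$. Lemma \ref{L.Tower}(d) gives $k\leq T_0$ with $A^kp\in Z'\cup N_0$. Suppose that $A^kp$ lies in the component of $N_0$ around $o$. By \eqref{E.shadow}, the curve $(\varphi_k,z_k)\in\sigma^{T_1}(\cC)$ passes within $r$ of $o$ in the coordinates $x,y$. Hence $\delta_1<|z_k-z(o)|<h$. Iteration by $A$ shrinks the differences in $x$ and $y$, and multiplies the difference of heights by $1/|c|$. After at most $m$ further iterates the latter belongs to $[|c|h,h)$. At that time the point is in $Z'$, by Lemma \ref{L.Tower}(c).
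\end{proof}

\subsection{Finiteness and absence of crossings}

Put
$$T=T_1+T_2+n+2,\qquad\cK=\sigma^T(\cC),\qquad\delta=\delta_1|c|^T.$$
The set $\cK$ is non-empty and $\Gamma$-invariant, and $\sigma(\cK)\subset\cK$.

\begin{prop}\label{P.Curves}
The family $\cK$ has the following properties.
\begin{enumerate}
\item For each compact $\Xi\subset\RR^3$ there is a finite set $\cF$ of continuous functions on $\RR$ such that, whenever $(\varphi,z)\in\cK$ and $(x,\varphi(x),z)\in\Xi$, the function $\varphi$ agrees on $I_M(x)$ with a member of $\cF$.
\item If $(\varphi,z),(\psi,z')\in\cK$, $|z-z'|\leq\delta$ and $x\in\RR$, then either $\varphi\leq\psi$ on $I_M(x)$ or $\varphi\geq\psi$ on $I_M(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p=(x,\varphi(x),z)$ and fix a history of $(\varphi,z)$. Lemma \ref{L.Visit} gives $k\leq T_2$ and $i$ with $A^kp\in Z'\cap Z_i$. By \eqref{E.shadow}, the part of $(B\varphi_{j+1},z_j)$ over $I_{M+1}(x^j)$ is within $(C_0+D+(M+1)L)\eta\leq\mu$ of $A^jp$. By Lemma \ref{L.Tower}(a), $A^jp\notin Z$ for $k<j\leq k+n$. So \eqref{E.mu} gives
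\begin{equation}\label{E.reset}
\begin{aligned}
\varphi_k&=q_iB\varphi_{k+1}&&\text{on }I_{M+1}(x^k),\\
\varphi_j&=B\varphi_{j+1}&&\text{on }I_{M+1}(x^j),\quad k<j\leq k+n.
\end{aligned}
\end{equation}

(1) For $p\in\Xi$, the parts of the curves $\varphi_j$ and $B\varphi_{j+1}$ over $I_{M+1}(x^j)$, $j\leq k$, lie in a compact set $\Xi'$ which depends only on $\Xi$. Only finitely many boxes meet $\Xi'$. Hence there are finitely many possibilities for the following data:
\begin{itemize}
\item $k$, $i$, the nodes of $Z_i$ in $I_{M+1}(x^k)$, and the values of $\varphi_k$ at them, which lie in the sets \eqref{E.grid};
\item for each $j<k$, the list of boxes which meet $\Xi'$ and contain points of height $z_j$.
\end{itemize}
These data determine a continuous function on $\RR$ as follows. Interpolate the values at the nodes affinely, and extend by constants. Then, for $j=k-1,\dots,0$, apply $B$ and round using only the boxes in the $j$-th list. By \eqref{E.reset} the first function agrees with $\varphi_k$ on $I_M(x^k)$. The value of a rounding at a point $t$ depends only on the function on $I_1(t)$, so by induction the function obtained at step $j$ agrees with $\varphi_j$ on $I_M(x^j)$. The case $j=0$ proves (1).

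(2) Take a history $(\psi_j,z_j')$ of $(\psi,z')$. We have $|z_j'-z_j|\leq\delta_1$. By Lemma \ref{L.Visit}(1), $\psi_j=\rho_{z_j}B\psi_{j+1}$ for all $j\leq k+n$. Thus the two histories are rounded by the same rules.

Suppose that $\varphi-\psi$ takes both signs on $I_M(x)$. By \eqref{E.mono} and induction, $\varphi_j-\psi_j$ takes both signs on $I_M(x^j)$ for all $j\leq k+n$. By Lemma \ref{L.Rho}, $B\varphi_{j+1}-B\psi_{j+1}$ takes both signs on $I_{M+1}(x^j)$, and so it vanishes somewhere there. Consequently the part of $(B\psi_{j+1},z_j)$ over this interval is within $C\eta\leq\mu$ of $A^jp$. So \eqref{E.reset} also holds for $\psi$, with the same $k$ and $i$.

By the second line of \eqref{E.reset}, the functions $B\varphi_{k+1}$ and $B\psi_{k+1}$ are $\lambda^nL$-Lipschitz on $I_{M+1}(x^k)$. They agree at some point of this interval. By \eqref{E.n}, all their values on it lie in one interval of length less than $\eta/K$, which contains at most one point of $y_i+\frac\eta2+\frac\eta K\ZZ$.

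The interval $I_{M+1}(x^k)$ contains at most $K$ nodes. They are consecutive, so their sets \eqref{E.grid} are pairwise disjoint. The two functions can be rounded to different values at a node only if a point of its set \eqref{E.grid} lies between them. Hence $q_iB\varphi_{k+1}$ and $q_iB\psi_{k+1}$ agree at all these nodes, with at most one exception. Their difference, which is $\varphi_k-\psi_k$, therefore does not change sign on $I_M(x^k)$. This is a contradiction.
\end{proof}

\section{Existence of attractors and repellers}\label{S.Proof}

\begin{prop}\label{P.Trap}
There are maps $G\in\cH$ with a trapping region and with $\|G\|$ arbitrarily small.
\end{prop}

\begin{proof}
We keep the notation of section \ref{S.Curves}. Let $\overline\varphi(x)$ be the mean of $\varphi$ on $I_M(x)$. The function $\overline\varphi$ is $L$-Lipschitz, and $|\overline\varphi-\varphi|\leq ML\eta$.

\smallskip
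\emph{Step 1: the region.}
We claim that every small enough $\nu\in(0,\eta]$ has this property:
\begin{itemize}
\item[$(*)$] if $(\varphi,z),(\psi,z')\in\cK$, $|z-z'|\leq\delta$, $\varphi\geq\psi$ on $I_M(x)$ and $\overline\varphi(x)-\overline\psi(x)\leq3\nu$, then $\varphi=\psi$ on $I_{M-1}(x)$.
\end{itemize}
After translating by $\Gamma$, the points of the two curves over $x$ lie in a fixed compact set. So on $I_M(x)$ the functions agree with members $F_1,F_2$ of a fixed finite set $\cF$. Consider the $x$, in a bounded range, for which $I_{M-1}(x)$ meets the closure of $\{F_1\neq F_2\}$. They form a compact set, on which $\int_{I_M(x)}|F_1-F_2|$ is continuous and positive. This proves the claim.

Let $X$ be the set of points $(x,y,t)$ such that
$$|y-\overline\varphi(x)|\leq\nu\quad\text{and}\quad|t-z|\leq\delta/3\quad\text{for some }(\varphi,z)\in\cK.$$
We call such a curve a \emph{witness} for the point. The set $X$ is $\Gamma$-invariant. By Proposition \ref{P.Curves}(1), the numbers $\overline\varphi(0)$, for curves of $\cK$ with $|z|\leq\delta$, form a locally finite set. So, reducing $\nu$, we may assume that $X\neq\RR^3$.

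\smallskip
\emph{Step 2: the map on $X$.}
For $p=(x,y,t)\in X$ with witness $(\varphi,z)$, put
$$g(p)=\overline{\sigma_z\varphi}\,(ax).$$
Then $|g(p)-by|\leq C_2\eta$, where $C_2=ML+D+|b|(ML+1)$. For $p'=(x',y',t')$ define
$$d(p,p')=|x-x'|+|t-t'|+\max\{y-y',0\}.$$
This function is not symmetric, but it satisfies the triangle inequality. We show that there is $L'\geq|b|$ such that
\begin{equation}\label{E.lip}
s\big(g(p)-g(p')\big)\leq L'\,d(p,p')
\end{equation}
for all $p,p'\in X$ and all witnesses $(\varphi,z)$ and $(\psi,z')$ for them.

Let $\nu_0=\min\{\nu/L,\delta/3\}$. If $d(p,p')\geq\nu_0$, the left side is at most $|b|(y-y')+2C_2\eta\leq(|b|+2C_2\eta/\nu_0)\,d(p,p')$.

If $d(p,p')<\nu_0$, then $|z-z'|\leq\delta$ and
$$\overline\varphi(x)-\overline\psi(x)\leq(y-y')+2\nu+L|x-x'|\leq3\nu.$$
By Proposition \ref{P.Curves}(2) and $(*)$, we have $\varphi\leq\psi$ on $I_{M-1}(x)$. By Lemma \ref{L.Visit}(1), $\sigma_{z'}\psi=\sigma_z\psi$. So \eqref{E.mono} gives $s\,\overline{\sigma_z\varphi}(ax)\leq s\,\overline{\sigma_{z'}\psi}(ax)$. The left side of \eqref{E.lip} is then at most $|a|L|x-x'|$, and \eqref{E.lip} is proved.

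Taking $p=p'$ shows that $g(p)$ does not depend on the witness. It follows that $g-by$ is $\Gamma$-periodic on $X$.

\smallskip
\emph{Step 3: extension.}
We use McShane's extension formula. Define $\tilde g$ on $\RR^3$ by
$$s\,\tilde g(p)=\min\Big\{|b|y+C_2\eta,\ \inf_{p'\in X}\big(s\,g(p')+L'd(p,p')\big)\Big\}.$$
As $L'\geq|b|$, the infimum is at least $|b|y-C_2\eta$. The function $s\tilde g$ is Lipschitz and non-decreasing in $y$, and by \eqref{E.lip} it equals $sg$ on $X$. The function $\omega_0=\tilde g-by$ is periodic and bounded by $C_2\eta$.

The map $G_0=B+\omega_0e$ sends $X$ into
$$X_0=\big\{(x,\overline\varphi(x),t):\ (\varphi,z)\in\cK,\ |t-z|\leq|c|\delta/3\big\},$$
because $\sigma(\cK)\subset\cK$. The $\overline\varphi$ are $L$-Lipschitz and $|c|<1$, so $X$ contains a neighborhood of $X_0$ of uniform size. Thus the interior $V$ of $X$ satisfies $\emptyset\neq V\neq\TT^3$ and $G_0(\overline V)\subset V$.

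For small $\zeta>0$, the map $G=B+(1-\zeta)\omega_0e$ is strictly monotone on center lines, so it belongs to $\cH$. It still satisfies $G(\overline V)\subset V$, and $\|G\|\leq C_2\eta$. Here $C_2$ depends only on $A$, and $\eta$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of the Main Theorem and of the Addendum]
We apply Proposition \ref{P.Smooth} three times. The first application gives hyperbolicity, and the other two remove the superfluous basic sets. We denote by $\Lambda_j^\pm$ the sets produced by the $j$-th application.

Starting from a map $G$ given by Proposition \ref{P.Trap}, we obtain $F_1$, whose chain-recurrent set is hyperbolic and is not all of $\TT^3$. Choose an attracting basic set of $F_1$, and a trapping region for which $\Lambda^+$ is this set. The second application gives $F_2$. The set $\Lambda_2^+$ is transitive, being a factor of a transitive set.

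Choose a repelling basic set $Q$ of $F_2$. It is not the proper attractor $\Lambda_2^+$, so it is contained in $\Lambda_2^-$. Take a trapping region of $F_2$ for which $\Lambda^-=Q$. Then $\Lambda^+$ is the complement of the open set $O$ of points whose backward orbit tends to $Q$, and it contains $\Lambda_2^+$. The third application gives $F_3$, with $\Lambda_3^-=\pi^-(Q)$ transitive and $\Lambda_3^+=\pi^+(\Lambda^+)$.

We claim that $\pi^+(\Lambda^+)=\pi^+(\Lambda_2^+)$. Let $p\in\Lambda^+\setminus\Lambda_2^+$. In the center line through $p$, let $I$ be the component of the complement of $\Lambda_2^+$ which contains $p$. The backward $F_2$-orbit of any point of $I$ tends to $\Lambda_2^-$, near which $F_2^{-1}$ contracts center segments. So that point is backward asymptotic to all nearby points of $I$. By connectedness, all points of $I$ are backward asymptotic to $p$, and $I$ misses $O$. Center lines are dense, so $I$ is not the whole line. It therefore has an endpoint $p'\in\Lambda_2^+$. The segment from $p$ to $p'$ lies in $\Lambda^+$, so $\pi^+(p)=\pi^+(p')$. This proves the claim, and it shows that $\Lambda_3^+$ is transitive.

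Let $f=F_3^{-1}$, $\cA=\Lambda_3^-$ and $\cR=\Lambda_3^+$. Then $f$ is real-analytic, partially hyperbolic and isotopic to $A$. Its chain-recurrent set is $\cA\cup\cR$. The center bundle is contracted by $f$ on the attractor $\cA$ and expanded on the repeller $\cR$.

At a point of $\cA\cup\cR$, the stable and unstable manifolds are transverse by hyperbolicity. Any other point goes to $\cA$ in the future and to $\cR$ in the past. Its stable and unstable manifolds are then tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$, so they are transverse too. Hence $f$ is structurally stable.

Finally, $\|F_3\|$ is as small as we wish if $\|G\|$ and $\xi$ are small, and $1/\kappa\leq\|Df|_{E^c}\|\leq1/\theta$. Taking $\kappa$ close to $|b|$ and $\theta$ close to $1$ gives the Addendum.
\end{proof}

\begin{proof}[Proof of the Corollary]
Isotopy classes of $\TT^3$ are determined by their linear parts \cite{Wal}. If the class contains a partially hyperbolic diffeomorphism, its linear part $A$ has an eigenvalue of modulus larger than $1$ and one of modulus smaller than $1$ \cite{BI}. When $A$ is hyperbolic, apply the Main Theorem to $A$ or to $A^{-1}$. The inverse of a map with a trapping region also has one.

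Otherwise the third eigenvalue is $\pm1$. There are then an integer linear form $l$ with $l\circ A=\pm l$ and an eigenvector $v$ with $l(v)=1$. Compose $A$ with the flow of $\sin(2\pi l(p))\,v$ for a small positive time. The result is partially hyperbolic, and $\{\frac14<l<\frac34 \bmod 1\}$ is a trapping region.

Partial hyperbolicity and the existence of a trapping region are $C^1$-open conditions. The proper compact sets $\Lambda^+$ and $\Lambda^-$ of a trapping region are saturated by strong unstable and strong stable leaves respectively. So neither foliation is minimal.
\end{proof}

\begin{obs}\label{R.Gan}
The step of \cite{Gan} which we cannot justify is item 6 of Lemma 3.1, on which its Lemma 3.4 builds. It appears to assume that two strong stable leaves of the repeller which meet one fiber of the semiconjugacy to $A$ also meet common fibers on both sides of it. We see nothing that prevents the two leaves from separating on one side. Our construction allows exactly this: Proposition \ref{P.Curves}(2) forbids local crossings, but it lets curves merge and split.
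\end{obs}

\end{document}
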